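\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pre}{\mathit{pred}}
\newcommand{\suc}{\mathit{succ}}
\newcommand{\Find}{\textsc{Find}}
\newcommand{\Scan}{\textsc{Scan}}
\newcommand{\Test}{\textsc{Test}}
\newcommand{\Visit}{\textsc{Visit}}

\title{Dynamic DFS in Undirected Graphs: near-linear update time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A depth first search (DFS) tree of an undirected graph with $n$ vertices and $m$ edges can be computed in $O(m+n)$ time. We study the cost of keeping such a tree while vertices and edges are inserted and deleted. Since the work of Baswana, Chaudhury, Choudhary and Khan (SODA 2016), the best update time has been $\sqrt{mn}$ up to logarithmic factors. We obtain the following deterministic results, both with a data structure of size $O(m\log n)$.
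\begin{enumerate}
\item \emph{Fully dynamic DFS tree}: A DFS tree can be maintained in $O(n\log^2 n)$ worst case time per update, under any online sequence of vertex and edge updates.
\item \emph{Fault tolerant DFS tree}: After preprocessing, a DFS tree of the graph that results from any $k$ updates can be reported in $O(nk+n\log^2 n)$ time.
\end{enumerate}
The first bound is within a factor $O(\log^2 n)$ of optimal for algorithms that store the tree explicitly. Under the OMv conjecture, the second cannot be improved by a polynomial factor.
\end{abstract}

\section{Introduction}

Depth first search has been a basic tool of graph algorithms since the work of Tarjan~\cite{Tarjan}. In an undirected graph its outcome has a short description. A rooted spanning forest is a \emph{DFS forest} if every edge of the graph joins a vertex to one of its ancestors. For a connected graph this is a \emph{DFS tree}, and we use the latter term loosely for both.

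An \emph{update} is the insertion or deletion of an edge, or of a vertex together with all its edges. In the \emph{fully dynamic} problem the updates arrive online, and a DFS tree is required after each of them. In the \emph{fault tolerant} problem a fixed graph $G$ is preprocessed. A query then gives a set $U$ of updates and asks for a DFS tree of the updated graph $G+U$.

\subsection{Existing results on dynamic DFS}

Baswana, Chaudhury, Choudhary and Khan~\cite{BCCK} gave the first worst case bounds below $O(m)$. Their main theorem is a data structure of size $O(m\log n)$ that reports a DFS tree after $k$ updates in $O(nk\log^4 n)$ time. By rebuilding it periodically they obtained a fully dynamic algorithm with update time $O(\sqrt{mn}\log^{2.5}n)$. They also showed that a constant number of updates can force $\Omega(n)$ changes in the tree.

Later work reduced the logarithmic factors or the space (see Table~\ref{tab}). To our knowledge the best bounds are those of Baswana, Gupta and Tulsyan~\cite{BGT}. For insertions alone, Chen et al.~\cite{CDWZZ} reached $O(n)$ time per update. Khan~\cite{Khan} obtained polylogarithmic parallel update time using $m$ processors.

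\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|}
\hline
Reference & Fault tolerant ($k$ faults) & Fully dynamic\\ \hline
Baswana et al.~\cite{BCCK} & $O(nk\log^4 n)$ & $O(\sqrt{mn}\log^{2.5}n)$\\
Nakamura, Sadakane~\cite{NS} & $O(nk\log^3 n/\log\log n)$ & $O(\sqrt{mn}\log^{1.75}n/\sqrt{\log\log n})$\\
Chen et al.~\cite{CDWZ} & $O(nk\log^2 n)$ & $O(\sqrt{mn}\log^{1.5}n)$\\
Baswana, Gupta, Tulsyan~\cite{BGT} & $O(nk\log n+n\log^2 n)$ & $O(\sqrt{mn\log n})$\\ \hline
This paper & $O(nk+n\log^2 n)$ & $O(n\log^2 n)$\\ \hline
\end{tabular}
\caption{Worst case time bounds for DFS in undirected graphs.}
\label{tab}
\end{table}

All the fully dynamic bounds in the table before ours balance a rebuilding cost of about $m$ against a cost of about $n$ for each update since the last rebuilding. On dense graphs this gives $n^{3/2}$, and it leaves the following question.
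\begin{itemize}
\item Can a DFS tree be maintained under both insertions and deletions in time nearly linear in $n$, however many edges the graph has?
\end{itemize}

\subsection{Our results}

Our main result answers this question.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that maintains a DFS forest of an undirected graph, under any online sequence of insertions and deletions of vertices and edges, in $O(n\log^2 n)$ worst case time per update. It uses $O(m\log n)$ space and $O(m\log^2 n)$ preprocessing time.
\end{theorem}

The forest is written out in full after every update, and its roots may be prescribed anew each time. The same tools sharpen the main theorem of~\cite{BCCK} in its original form.

\begin{theorem}\label{thm:ft}
An undirected graph $G$ can be preprocessed deterministically, in $O(m\log^2 n)$ time, into a data structure of size $O(m\log n)$ that reports a DFS forest of $G+U$, for any set $U$ of $k$ updates, in $O(nk+n\log^2 n)$ time.
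\end{theorem}

Section~\ref{sec:lb} shows that the polynomial part of each bound is optimal, the first for explicitly stored trees and the second under the OMv conjecture. We do not close the remaining factor of $\log^2 n$ in Theorem~\ref{thm:main}. The structure of~\cite{BGT} also keeps two advantages. Its space and preprocessing time are linear, and its query bound holds with $k$ replaced by the largest number of faults on a root-to-leaf path.

\subsection{Main idea}

We do not derive the new DFS tree from the previous one. Instead we maintain a partition of the vertices into paths. Each path has a list of \emph{watchers}, and for every edge, one endpoint watches the path of the other. From such a partition a DFS tree can be computed in time nearly linear in the total length of the lists. The heavy paths of a DFS tree give a partition of total length $O(n\log n)$.

A few paths, called \emph{open}, are watched by all vertices. An update adds at most two open paths, so the task is to keep their number small. Walk inwards from an end of each open path until about $s$ vertices outside the open paths have been seen as neighbors. If there are more than $n/s$ open paths, two of these walks see the same vertex, and their paths can be joined through it. The pieces cut off by the join need only $s$ watchers each. So one open path disappears at the price of $O(1)$ cuts and $O(s)$ new watchers. In particular, $O(2^j)$ open paths can be reduced to $2^j$ at the price of $O(2^j)$ cuts and only $O(n)$ new watchers.

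We use this at $O(\log n)$ levels. Level $j$ has at most $2^j$ open paths, and it is recomputed from level $j+1$ once in $2^j$ updates. It differs from level $j+1$ by $O(2^j)$ cuts, so its adjacency information can be derived from that level at a cost of $O(n\log n)$ per cut, without reading all the edges. The numbers of watchers add up over the levels to $O(n\log n)$.

Several ingredients are borrowed. Reduced adjacency lists, the components property behind them, and overlapped rebuilding were used for dynamic DFS in~\cite{BCCK}. Path halving is due to Aggarwal and Anderson~\cite{AA}. A traversal guided by heavy paths, in which a vertex queries only the paths above it, is the idea of~\cite{BGT}, and watcher lists generalize it. Joining paths while giving up their end portions is also how the parallel algorithms of~\cite{AA,AAK} shrink a path separator, and rebuilding at geometric time scales goes back to Bentley and Saxe~\cite{BS}. Our contribution is the joining rule of Section~\ref{sec:merge}, with its additive cost, and its combination with a layered index.

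Section~\ref{sec:ds} describes the index and Section~\ref{sec:cover} defines the partition. Section~\ref{sec:dfs} computes a DFS tree from them, and Section~\ref{sec:merge} adapts them to updates. Theorems~\ref{thm:ft} and~\ref{thm:main} are proved in Sections~\ref{sec:ft} and~\ref{sec:dyn}.

\section{Preliminaries}\label{sec:prelim}

Graphs are simple and undirected. Throughout, $n\ge2$ and $m$ are upper bounds on the numbers of vertices and edges, with $n\le m\le n^2$, and vertices have names in $\{1,\dots,n\}$. We use a word RAM with words of $\Theta(\log n)$ bits and measure space in words. Logarithms are to base 2. We need the following notions.

\begin{itemize}
\item An \emph{ordering} $\pi$ of a graph $H$ is a list of its vertices. We identify vertices with their positions. An \emph{interval} $[x,y]$ is a set of consecutive positions.
\item For $0\le c\le|V(H)|$, \emph{gap} $c$ lies between positions $c$ and $c+1$.
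\item $\pre(u,c)$ is the largest position $\le c$ of a neighbor of $u$, or $-\infty$ if there is none. Likewise $\suc(u,c)$ is the smallest position $>c$ of a neighbor of $u$, or $+\infty$.
\item $H'$ \emph{differs from $H$ at $D$} if $H-D=H'-D$. Such an $H'$ is given by $D$ and the adjacency lists in $H'$ of the vertices of $D\cap V(H')$.
\end{itemize}

An update \emph{touches} one vertex: the vertex inserted or deleted, or one fixed endpoint of the edge inserted or deleted. After $k$ updates the graph differs from the original at the set of touched vertices, which has size at most $k$.

Whenever $x-1\le c\le y$, the definitions give
\begin{equation}\label{eq:gap}
u\text{ has a neighbor in }[x,y]\iff \pre(u,c)\ge x\ \text{ or }\ \suc(u,c)\le y .
\end{equation}

We use one data structure as a black box.

\begin{theorem}[Hagerup, Miltersen and Pagh~\cite{HMP}]\label{thm:dict}
A static dictionary on $N$ one-word keys, each with $O(1)$ words of associated data, with size $O(N)$ and worst case lookup time $O(1)$, can be constructed deterministically in $O(N\log N)$ time.\footnote{The construction uses multiplication and some constants that depend only on the word length.}
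\end{theorem}

\section{Data Structure}\label{sec:ds}

An \emph{index of height $h$} for a graph $H$ with ordering $\pi$ consists of a base and $h$ layers, described below. For a vertex $u$ and an interval $I$ it answers the following queries.
\begin{enumerate}
\item $\Find(u,I)$ returns the first neighbor of $u$ in $I$ (or, on request, the last), if there is one. It takes $O(h+\log n)$ time.
\item $\Scan(I)$ returns the first neighbor in $I$ (or, on request, the last) of every vertex. It takes $O(n(h+1))$ time.
\item $\Test(u,I)$ tells whether $u$ has a neighbor in $I$. It takes $O(1)$ time once $I$ has been \emph{prepared}. Preparing $I$ takes $O(h+\log n)$ time and serves all $u$.
\end{enumerate}
We describe $\Find$ and $\Scan$ for first neighbors. Last neighbors are symmetric.

\subsection{The base}

Store the adjacency lists sorted by position. Then $\Find$ is a binary search.

For $\Scan$, greedily choose $O(m/n)$ gaps as checkpoints, including the first and the last gap, so that the vertices between consecutive checkpoints have total degree at most $2n$. Store $\pre(u,c)$ and $\suc(u,c)$ for every vertex $u$ and checkpoint $c$. This takes $O(m)$ time and space. Given $[x,y]$, let $c$ be the first checkpoint with $c\ge x$, and read in order the adjacency lists of $x,\dots,\min(c,y)$. A vertex $u$ that does not occur in them has answer $\suc(u,c)$ if this is at most $y$, and no answer otherwise. The time is $O(n)$.

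For $\Test$ we use a standard device from one-dimensional range reporting (see~\cite{ABR}). For each vertex $u$ and each dyadic interval $J$ containing a neighbor of $u$, store the first and last such neighbor under the key $(u,J)$, using Theorem~\ref{thm:dict}. There are $O(m\log n)$ keys. A single position is dyadic and needs one lookup. To prepare $[x,y]$ with $x<y$, find the smallest dyadic interval containing it. Its halves $J_1$ and $J_2$ contain $x$ and $y$ respectively. Then $u$ has a neighbor in $[x,y]$ exactly when its last neighbor in $J_1$ is at least $x$ or its first neighbor in $J_2$ is at most $y$. This proves the first of our two lemmas on indices.

\begin{lemma}\label{lem:base}
An index of height $0$ and size $O(m\log n)$ can be built for any ordering in $O(m\log^2 n)$ time.
\end{lemma}

\subsection{Adding a layer}

\begin{lemma}\label{lem:layer}
Suppose we have an index of height $h$ for $(H,\pi)$, and $H'$ differs from $H$ at $D$. Let $\pi'$ be an ordering of $H'$ given as a concatenation of $b$ \emph{blocks}. Each block is either a single vertex of $D$, or an interval of $\pi$ that avoids $D$, possibly reversed. Put $B=b+|D|+1$. Then an index of height $h+1$ for $(H',\pi')$ can be built in $O(nB(h+1))$ time and $O(nB)$ additional space. The old index is not modified.
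\end{lemma}

\begin{proof}
Call the gaps at the ends of blocks \emph{boundaries}. The new layer has arrays that give the block of each position and translate positions between $\pi$ and $\pi'$. It stores $\pre(u,c)$ and $\suc(u,c)$, with respect to $(H',\pi')$, for
\begin{itemize}
\item every vertex $u\notin D$ and every boundary $c$, and
\item every vertex $u\in D\cap V(H')$ and every gap $c$.
\end{itemize}
Entries of the second kind come from the adjacency list of $u$ in $O(n)$ time per vertex. For the first kind, compute the first and last neighbor of every $u\notin D$ in every block, and sweep over the blocks once in each direction. A block that is a vertex of $D$ is handled by its adjacency list. Any other block is handled by two calls to $\Scan$ in the old index, which is valid because $H-D=H'-D$. This gives the stated time and space.

\emph{$\Find$ and $\Scan$.} Let $I=[x,y]$. If $u\in D$ or $x\in D$, then $\suc(u,x-1)$ is stored and determines the answer. Otherwise let $c$ be the last position in the block of $x$. The set $[x,\min(c,y)]$ is an interval of $\pi$. Ask the old index for the first neighbor of $u$ in it, or for the last if the block is reversed. If there is none, $\suc(u,c)$ determines the answer. So the layer adds $O(1)$ time to $\Find$. The interval and the direction passed down do not depend on $u$. Hence $\Scan$ makes at most one call to the old index, and the layer adds $O(n)$ time to it.

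\emph{$\Test$.} Number the layers $1,\dots,h+1$ upwards and give the base number $0$. The new layer also stores, for each $u$, the highest layer $\mathit{home}(u)$ whose set $D$ contains $u$, or $0$ if there is none. This array is copied from the layer below and amended.

To prepare $I$, start at the top. If $I=[x,y]$ in the current layer and some boundary $c$ satisfies $x-1\le c\le y$, record $c$ and stop. Otherwise $I$ lies inside one block, which is not a vertex of $D$. Then $I$ is also an interval one layer down, and we continue there. If we reach the base, we prepare $I$ in it. Record the layer $g$ at which we stopped and the endpoints of $I$ in every layer visited. This takes $O(h+\log n)$ time.

To test $u$, let $i=\max(g,\mathit{home}(u))$. No layer above $i$ has $u$ or a vertex of $I$ in its set $D$, so the query can be answered in the graph of layer $i$. If $i=0$, use the base. If $i=g>0$, apply~\eqref{eq:gap} at the recorded boundary. If $i>g$, then layer $i$ stores the entries of $u$ at every gap, and~\eqref{eq:gap} applies again. Each case takes $O(1)$ time.
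\end{proof}

\section{Watched Path Covers}\label{sec:cover}

\begin{definition}\label{def:cover}
A \emph{watched path cover}, or simply a \emph{cover}, of $H$ consists of an ordering $\pi$ and a partition of $\pi$ into intervals, each of which is a path of $H$ in the order given by $\pi$. A single vertex counts as a path. Each path is \emph{open} or \emph{closed}, and so are its vertices. Each closed path $P$ has a list $W(P)$ of \emph{watchers}. For an open path we put $W(P)=V(H)$. Writing $P_v$ for the path containing $v$, we require
\begin{equation}\tag{W}\label{eq:W}
u\in W(P_v)\quad\text{or}\quad v\in W(P_u)\qquad\text{for every edge }uv\text{ of }H .
\end{equation}
The \emph{width} of the cover is the maximum of $|W(P)|$ over the closed paths, and its \emph{weight} is the sum. An \emph{indexed cover} is a cover together with an index for $(H,\pi)$.
\end{definition}

A list may contain names of deleted vertices. These count towards its size and are otherwise ignored. Lists are never modified, so several paths can point to the same list, which then counts in the weight once for each of them. Apart from the lists, a cover takes $O(n)$ space.

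Condition~\eqref{eq:W} holds automatically for edges with an open endpoint. It is preserved when a vertex becomes open, and when a closed path is cut into pieces that all keep its list.

To obtain a first cover, fix an integer $s$ with $1\le s\le n$ and compute a DFS forest $T$ of $H$. Let $T(v)$ denote the vertex set of the subtree of $v$. Partition $T$ into heavy paths~\cite{ST} by continuing from each non-leaf to a child with the largest subtree, and concatenate these paths to form $\pi$. A heavy path $P$ with top vertex $t$ is open if $|T(t)|>s$. Otherwise it is closed, with $W(P)=T(t)$.

Every edge joins some $v$ to a descendant $u$, and then $u\in W(P_v)$. So~\eqref{eq:W} holds. The path from a vertex to its root meets at most $1+\log n$ heavy paths, which bounds the number of lists containing that vertex. To count the open paths, take on each of them the lowest vertex $z$ with $|T(z)|>s$. The largest child subtree of $z$ has at most $s$ vertices, so none of the chosen vertices is a proper ancestor of another. Their subtrees are therefore disjoint, and there are at most $n/s$ of them. Together with Lemma~\ref{lem:base}, this gives the following.

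\begin{lemma}\label{lem:init}
For any integer $1\le s\le n$, we can build an indexed cover of height $0$ with at most $n/s$ open paths, width at most $s$ and weight at most $n(1+\log n)$. This takes $O(m\log^2 n)$ time and $O(m\log n)$ space.
\end{lemma}

\section{Computing a DFS Tree from a Cover}\label{sec:dfs}

Suppose we have an indexed cover of $H$ of height $O(\log n)$, with $q$ open paths and weight $\Lambda$. The traversal below follows the pattern of~\cite{BCCK,BGT}. It visits a whole piece of a path at once, and then builds a short \emph{reduced adjacency list} $L(v)$ for each vertex $v$ of the piece. To save a logarithmic factor, it handles the watchers that remain adjacent to the rest of the path with $\Test$ alone.

\subsection{The algorithm}

For each path $P$ we keep its set $R(P)$ of unvisited vertices, which is always an interval or empty. We also keep a list $A(P)$, initially $W(P)\cap V(H)$. For each vertex we compute beforehand the paths that it watches. All lists $L(v)$ start empty.

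As long as there is an unvisited vertex, choose any such vertex $x$, make it a root and call $\Visit(x)$. The call $\Visit(x)$ does the following, where $P=P_x$.

\begin{enumerate}
\item Let $\sigma=(x_1,\dots,x_r)$ be the part of $R(P)$ from $x_1=x$ to the end of $R(P)$ farther from $x$. Mark these vertices visited, remove them from $R(P)$, and make $x_{i+1}$ a child of $x_i$ for $1\le i<r$. We call $x_i$ \emph{deeper} than $x_j$ if $i>j$.
\item For each $v\in\sigma$ and each path $Q$ that $v$ watches, use $\Find$ to look for a neighbor of $v$ in $R(Q)$. If there is one, add it to $L(v)$.
\item Remove the visited vertices from $A(P)$. Prepare $R(P)$ and test each remaining $u\in A(P)$ against it. If $u$ has no neighbor in $R(P)$, remove $u$ from $A(P)$. In that case also use $\Find$ to get the deepest neighbor $v$ of $u$ in $\sigma$, and add $u$ to $L(v)$ if $v$ exists.
\item Set $p=0$. For each $u$ still in $A(P)$, do the following: while $p<r$ and $u$ has a neighbor among $x_{p+1},\dots,x_r$, increase $p$ by one and set $u^*=u$. If $p>0$ at the end, add $u^*$ to $L(x_p)$.
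\item For $i=r,r-1,\dots,1$, go through $L(x_i)$. For each $u\in L(x_i)$ that is unvisited when its turn comes, make $u$ a child of $x_i$ and call $\Visit(u)$.
\end{enumerate}

\subsection{Correctness}

Consider the end of step 4. No vertex of $A(P)$ has a neighbor deeper than $x_p$. If $p>0$, then $u^*$ has a neighbor among $x_p,\dots,x_r$, so it is adjacent to $x_p$. Thus step 4 finds the deepest vertex of $\sigma$ with a neighbor in $A(P)$. In particular, every entry of every list $L(v)$ is a neighbor of $v$.

\begin{lemma}\label{lem:lists}
After step 4, let $C$ be a component of the subgraph induced by the unvisited vertices. If $x_i$ is the deepest vertex of $\sigma$ with a neighbor in $C$, then $L(x_i)$ contains a vertex of $C$.
\end{lemma}

\begin{proof}
Let $u\in C$ be a neighbor of $x_i$. If $x_i\in W(P_u)$, then step 2 adds a vertex of $R(P_u)$ to $L(x_i)$. The set $R(P_u)$ is a path of unvisited vertices containing $u$, so it lies in $C$.

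Otherwise $u\in W(P)$ by~\eqref{eq:W}. Until the present call, $u$ was unvisited and had the neighbor $x_i$ in $R(P)$. So $u$ is in $A(P)$ when step 3 begins. If step 3 removes $u$, it adds $u$ to $L(x_i)$, because $x_i$ is the deepest neighbor of $u$ in $\sigma$. If step 3 keeps $u$, then $u$ has a neighbor in $R(P)$, and hence $R(P)\subseteq C$. Every vertex kept by step 3 is unvisited and has a neighbor in $R(P)$, so $u\in A(P)\subseteq C$. Step 4 therefore ends with $p=i$ and $u^*\in C$.
\end{proof}

Let $X$ be the component of $x$ among the unvisited vertices when $\Visit(x)$ is called. We show by induction on $|X|$ that the call visits exactly $X$ and builds a DFS tree of $H[X]$ rooted at $x$.

Every component $C$ of $H[X]-\sigma$ has a neighbor in $\sigma$. Let $x_i$ be the deepest one. By induction, each recursive call of step 5 visits exactly one such component and builds a DFS tree of it. The lists of vertices deeper than $x_i$ contain no vertex of $C$, whereas $L(x_i)$ contains one by Lemma~\ref{lem:lists}. So $C$ is visited, and its tree hangs from $x_i$. Every edge leaving $C$ in $H[X]$ ends in $\{x_1,\dots,x_i\}$, and these vertices are ancestors of all of $C$. Any two vertices of $\sigma$ are related as ancestor and descendant. This completes the induction.

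\subsection{Time complexity analysis}

The lists of all paths, open and closed, have total length at most $\Lambda+qn$.
\begin{itemize}
\item Step 2 makes at most one call to $\Find$ for each pair of a path and a watcher over the whole traversal. So does step 3.
\item Step 1 at least halves $R(P)$, so $P$ is entered at most $1+\log n$ times. On each entry, steps 3 and 4 make $O(|W(P)|+r)$ calls to $\Test$ and prepare at most $r+1$ intervals, since step 4 needs a new interval only when $p$ increases.
\item The values of $r$ sum to at most $n$ over all calls. Step 5 reads each reduced list once.
\end{itemize}
A call to $\Find$ or a preparation costs $O(\log n)$, and a call to $\Test$ costs $O(1)$. Adding up gives the following bound.

\begin{theorem}\label{thm:report}
Given an indexed cover of $H$ of height $O(\log n)$ with $q$ open paths and weight $\Lambda$, a DFS forest of $H$ can be computed in $O((\Lambda+qn+n)\log n)$ time and $O(\Lambda+qn+n)$ working space.
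\end{theorem}

\section{Handling Multiple Updates}\label{sec:merge}

The main step in adapting a cover to updates is to reduce its number of open paths. Suppose we have an indexed cover of $H$ of height $h$, with ordering $\pi$, with $q$ open paths and width at most $s$. Here $s$ is an integer with $1\le s\le n$. We construct a cover with at most $n/s$ open paths.

\subsection{Joining open paths}

During the procedure, closed paths remain intervals of $\pi$. An open path is stored as a sequence of \emph{blocks}, each an interval of $\pi$ in one of its two directions. Initially each open path is one block.

An open path is either \emph{active} or \emph{parked}, and initially all are active. A parked path $Q$ has a distinguished end vertex $w_j$ called its \emph{tip}, a possibly empty sequence $w_1,\dots,w_{j-1}$ called its \emph{tail}, and a set $Z(Q)$ called its \emph{territory}. We maintain three invariants.

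\begin{itemize}
\item[$I_1$:] The paths partition $V(H)$ and satisfy~\eqref{eq:W}. Every closed path has at most $s$ watchers.
\item[$I_2$:] The territories are pairwise disjoint, and each consists of at least $s$ closed vertices.
\item[$I_3$:] For each parked $Q$, the sequence $w_1,\dots,w_j$ is a path of $H$. The tail, if nonempty, is one of the closed paths and lies in $Z(Q)$. Every other vertex $z\in Z(Q)$ is adjacent to some $w_g$ with $g\le j$, and $g$ is stored with $z$.
\end{itemize}

While there is an active path $P$, we perform the following \emph{step}. Let $v_1,\dots,v_\ell$ be the block at one end of $P$, listed from that end. Let $N_i$ be the set of vertices that are closed at the start of the step and have a neighbor among $v_1,\dots,v_i$. Put
\[
Z_i=N_i\cup\{v_1,\dots,v_{i-1}\}.
\]
Call $i\in\{1,\dots,\ell\}$ a \emph{stop} if $|Z_i|\ge s$ or $N_i$ meets a territory. Let $i$ be the first stop, or $i=\ell+1$ if there is no stop.

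If $i>1$, cut $v_1,\dots,v_{i-1}$ off $P$ and make it a closed path with the list $Z_{i-1}\cup\{v_{i-1}\}$. Then exactly one of three cases applies.

\begin{enumerate}
\item[(a)] \emph{Drop:} $i=\ell+1$. The whole block has been closed. What remains of $P$, if anything, stays active.
\item[(b)] \emph{Park:} $i\le\ell$ and $N_i$ meets no territory. Park $P$ with tip $v_i$, tail $v_1,\dots,v_{i-1}$ and territory $Z_i$.
\item[(c)] \emph{Join:} $i\le\ell$ and $N_i$ contains a vertex $z\in Z(Q)$ for some parked $Q$. Since $i$ is the first stop, $z$ is adjacent to $v_i$. Let $Q$ have tail $w_1,\dots,w_{j-1}$ and tip $w_j$. Define the \emph{link} to be
\[
\begin{array}{ll}
w_{j-1},\dots,w_g &\text{if $z=w_g$ lies on the tail},\\
w_{j-1},\dots,w_g,\,z &\text{otherwise, where $g$ is the index stored with $z$}.
\end{array}
\]
In the second line the link is just $z$ when $g=j$. Remove the link from the closed paths. The pieces that remain of those paths keep their lists. Concatenate $Q$, the link and $P$ into one active open path, and release the territory of $Q$.
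\end{enumerate}

\subsection{Correctness}

We check that a step preserves the invariants.

Suppose $i>1$. Since $i-1$ is not a stop, $|Z_{i-1}|<s$, so the new list has at most $s$ entries. This list contains $v_1,\dots,v_{i-1}$ and all their previously closed neighbors. It therefore takes care of every edge that has just lost its last open endpoint, and $I_1$ is preserved. Closing vertices does not affect existing tails or territories. This settles case (a).

In case (b), $i$ is a stop and $N_i$ meets no territory, so $|Z_i|\ge s$. The vertices $v_1,\dots,v_{i-1}$ were open at the start of the step, so they lie in no territory either. All of $Z_i$ is now closed. Hence $I_2$ holds, and $I_3$ holds by the definition of $N_i$.

In case (c), $I_3$ shows that the link is a path that starts at a neighbor of the tip of $Q$. It ends at $z$, which is a neighbor of the end $v_i$ of $P$. Its vertices were closed, so they are not on $P$ or $Q$. Thus the concatenation is a path of $H$. Opening vertices and cutting closed paths preserve $I_1$. The link lies inside $Z(Q)$. By $I_2$ and $I_3$ it avoids all other territories and tails, so these invariants continue to hold for the other parked paths.

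When the procedure ends, every open path is parked. By $I_2$ there are at most $n/s$ of them.

\subsection{Time complexity analysis}

A join lowers the number of open paths by one, and no step raises it. So at any time, the number of joins so far plus the number of parked paths is at most $q$. This sum is exactly the number of park steps so far. Hence there are at most $q$ joins and at most $q$ park steps.

A join creates at most two blocks, namely a part of the tail and the vertex $z$. So at most $3q$ blocks ever exist, if we regard a shortened block as the same block. Each drop destroys a block. The procedure therefore ends after at most $5q$ steps.

A step creates at most one new list. A join, in addition, cuts at most one closed path into two pieces, namely the path that contains $z$ when $z$ is not on the tail. The tail itself only gets shorter. Each of these events adds at most $s$ to the weight, so the weight grows by at most $6qs$.

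One call to $\Scan$ gives every vertex its first neighbor among $v_1,\dots,v_\ell$. Bucketing the closed vertices by this neighbor yields the first stop, the new list and the new territory in $O(n)$ time. The remaining bookkeeping also takes $O(n)$ time. So a step takes $O(n(h+1))$ time.

Finally, let $\pi'$ list the closed vertices in the order of $\pi$, followed by the open paths. Every path is an interval of $\pi'$. The open paths consist of at most $3q$ intervals of $\pi$, so the closed vertices form at most $3q+1$ intervals of $\pi$. Lemma~\ref{lem:layer} with $D=\emptyset$ and $b\le6q+1$ provides an index for $\pi'$. We have shown the following.

\begin{lemma}\label{lem:join}
An indexed cover of height $h$ with $q$ open paths and width at most $s$ can be turned into one of height $h+1$ with at most $n/s$ open paths and width at most $s$. The weight grows by at most $6qs$. This takes $O(n(q+1)(h+1))$ time and $O(n(q+1))$ additional space.
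\end{lemma}

\subsection{Incorporating the updates}

Now let $H'$ differ from $H$ at $D$, where $|D|\le k$. Remove the vertices of $D$ from the ordering and from their paths. The pieces of a path keep its type and its list. Then append each vertex of $D\cap V(H')$ as an open path by itself.

The result is a cover of $H'$, because an edge that avoids $D$ is an edge of $H$ and every other edge has an open endpoint. Each removal adds at most one path. So there are at most $q+2k$ open paths, and the weight has grown by at most $ks$. The new ordering has at most $2k+1$ blocks, and Lemma~\ref{lem:layer} provides an index for it. We then apply Lemma~\ref{lem:join}. Both stages work on a copy of the $O(n)$-word description of the cover. This gives the tool on which both of our results rest.

\begin{theorem}\label{thm:refresh}
Suppose we have an indexed cover of $H$ of height $h$, with at most $q$ open paths, width at most $s$ and weight $\Lambda$, where $1\le s\le n$ is an integer. Let $H'$ differ from $H$ at a set of at most $k$ vertices, and put $K=q+2k+1$. In $O(nK(h+1))$ time and $O(nK)$ additional space we can build an indexed cover of $H'$ with
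\[
\text{height }h+2,\qquad \text{at most }n/s\text{ open paths},\qquad \text{width}\le s,\qquad \text{weight}\le\Lambda+7Ks .
\]
The new structure refers to the old one and does not modify it.
\end{theorem}

\section{Fault tolerant DFS Tree}\label{sec:ft}

Let $s=\lceil n/\log n\rceil$, and preprocess $G$ by Lemma~\ref{lem:init}. The resulting cover has at most $\log n$ open paths and weight $O(n\log n)$.

Given a set $U$ of $k$ updates, compute the adjacency lists in $G+U$ of the touched vertices, in $O(nk)$ time. Apply Theorem~\ref{thm:refresh} with $h=0$ and $K=O(k+\log n)$. In $O(nk+n\log n)$ time we obtain an indexed cover of $G+U$ of height 2, with at most $\log n$ open paths and weight
\[
O(n\log n+Ks)=O(n\log n+nk/\log n).
\]
Theorem~\ref{thm:report} now reports a DFS forest in $O(nk+n\log^2 n)$ time. The query uses $O(nk+n\log n)$ temporary space and leaves the preprocessed structure unchanged. This proves Theorem~\ref{thm:ft}.

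\section{Fully dynamic DFS}\label{sec:dyn}

Let $G_t$ be the graph after $t$ updates. Put $\lambda=\lfloor\log(m/n)\rfloor$, and for $0\le j\le\lambda$ put $s_j=\lceil n/2^j\rceil$. Since $2^\lambda\le n$, we have $s_j\le2n/2^j$.

\subsection{Snapshots}

For each \emph{level} $j\in\{0,\dots,\lambda\}$ and each multiple $t$ of $2^j$, we define an indexed cover $S_j(t)$ of $G_t$, called a \emph{snapshot}.
\begin{itemize}
\item $S_\lambda(t)$ is built from $G_t$ by Lemma~\ref{lem:init} with $s=s_\lambda$.
\item For $j<\lambda$, the snapshot $S_j(t)$ is built from its \emph{parent} $S_{j+1}(t')$ by Theorem~\ref{thm:refresh} with $s=s_j$. Here
\[
t'=\max\bigl\{0,\ 2^{j+1}\bigl(\lfloor t/2^{j+1}\rfloor-1\bigr)\bigr\},\qquad\text{so that}\qquad 0\le t-t'\le3\cdot2^j .
\]
\end{itemize}

\begin{lemma}\label{lem:snap}
The snapshot $S_j(t)$ has height $2(\lambda-j)$, at most $2^j$ open paths, width at most $s_j$, and weight at most $n(1+\log n)+126\,n(\lambda-j)$. For $j<\lambda$ it can be built from its parent in $O(2^jn\log n)$ time and $O(2^jn)$ additional space.
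\end{lemma}

\begin{proof}
We use downward induction on $j$. For $j=\lambda$ the claim is Lemma~\ref{lem:init}, as $n/s_\lambda\le2^\lambda$. For $j<\lambda$, the parent has width at most $s_{j+1}\le s_j$ and at most $2^{j+1}$ open paths. The graph $G_t$ differs from $G_{t'}$ at no more than $3\cdot2^j$ vertices. So Theorem~\ref{thm:refresh} applies with $K\le9\cdot2^j$ and $h=O(\log n)$. It leaves at most $n/s_j\le2^j$ open paths and adds at most $7Ks_j\le126\,n$ to the weight.
\end{proof}

In particular, $S_0(t)$ has height $O(\log n)$, at most one open path and weight $O(n\log n)$. By Theorem~\ref{thm:report} it yields a DFS forest of $G_t$ in $O(n\log^2 n)$ time. It remains to have $S_0(t)$ ready at time $t$.

\subsection{Overlapped rebuilding}

\paragraph{The schedule.}
All snapshots $S_j(0)$ are built during preprocessing, in $O(m\log^2 n)$ total time. For $t>0$, the construction of $S_j(t)$ is spread evenly over the $2^j$ updates $t,\dots,t+2^j-1$. Its parent is complete before it starts. Indeed, either $t'=0$, or the parent was finished during update $t'+2^{j+1}-1<t$. The snapshot $S_0(t)$ is built entirely during update $t$, as required.

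\paragraph{The input of each construction.}
We keep the current graph in adjacency lists with cross pointers, at a cost of $O(n)$ per update. For each update we also record the touched vertex and a copy of its adjacency list just after the update, or the fact that it was deleted. We keep the last $4\cdot2^\lambda$ records, which take $O(m)$ space and include all those needed by constructions in progress.

Let $D$ be the set of vertices touched by updates $t'+1,\dots,t$. Whether $G_t$ has an edge between $v\in D$ and $u\notin D$ is shown by the last record of $v$ in this range. For $u,v\in D$ it is shown by the later of their two last records. So the input to Theorem~\ref{thm:refresh} can be assembled in $O(n(t-t'+1))$ time. In the same way, $G_t$ is recovered for $S_\lambda(t)$ in $O(m)$ time from the records and the adjacency lists stored in $S_\lambda(t-2^\lambda)$, which is complete by then. We count this work as part of the respective construction. Constructions read only records and completed snapshots, so later updates do not disturb them.

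\paragraph{Time.}
During any update, one construction is in progress at each level. By Lemma~\ref{lem:snap}, each level $j<\lambda$ costs $O(n\log n)$ per update. Level $\lambda$ costs $O(m\log^2 n/2^\lambda)=O(n\log^2 n)$ per update. There are $O(\log n)$ levels, and reporting the forest costs $O(n\log^2 n)$. The worst case update time is thus $O(n\log^2 n)$.

\paragraph{Space.}
A snapshot refers only to its chain of ancestors. If $S_j(\tau)$ is an ancestor of $S_i(t)$, then
\[
t-\tau\le3(2^i+\dots+2^{j-1})=3(2^j-2^i).
\]
The construction of $S_i(t)$ ends with update $t+2^i-1<\tau+3\cdot2^j$. So $S_j(\tau)$ can be discarded after update $\tau+3\cdot2^j$. At level $\lambda$ this also leaves it available for recovering the next graph. Hence $O(1)$ snapshots per level are stored at any time, and the total space is
\[
O(m\log n)+\sum_{j<\lambda}O(2^jn)=O(m\log n).
\]
This completes the proof of Theorem~\ref{thm:main}.

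\medskip\noindent\textbf{Note:} The bound $m$ affects only space and preprocessing, so $m=n^2$ may always be used. The usual global rebuilding also lets both bounds follow the current size of the graph. It takes $\Omega(m/n)$ updates to change $n$ or $m+n$ by a constant factor, and over that many updates a new instance can be built at $O(n\log^2 n)$ time per update.

\section{Lower Bounds}\label{sec:lb}

Both arguments in this section are small variations of known ones. We include them to make precise in what sense our bounds are tight.

\subsection{Explicit maintenance}

The $\Omega(n)$ bound of~\cite{BCCK} is stated for a fixed root. Three copies of the same gadget extend it to algorithms that may choose their roots.

Let $\ell=\lfloor(n-7)/3\rfloor$. Take three copies of $K_{2,\ell}$, where $\{x_i,y_i\}$ is the side of size two in copy $i$, and one further vertex $c$. Obtain $G_x$ by joining $c$ to $x_1,x_2,x_3$, and $G_y$ by joining $c$ to $y_1,y_2,y_3$ instead. Six edge updates turn either graph into the other.

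Fix any DFS trees of $G_x$ and $G_y$. Some copy $i$ contains neither root. In $G_x$ the traversal enters this copy at $x_i$, moves to one of its $\ell$ other neighbors and then to $y_i$. The remaining $\ell-1$ vertices become children of $y_i$. In $G_y$, symmetrically, $\ell-1$ of these $\ell$ vertices become children of $x_i$. So at least $\ell-2$ parents differ. Alternating between the two graphs gives the following.

\begin{theorem}
Any algorithm that explicitly stores the parent of each vertex in a DFS forest needs $\Omega(n)$ time per update, even amortized and even under edge updates only.
\end{theorem}

\subsection{Vertex failures}

We use the OMv conjecture of Henzinger et al.~\cite{HKNS} in its equivalent form with preprocessing. It states that for no $\varepsilon>0$ can an $N\times N$ Boolean matrix $M$ be preprocessed in polynomial time so that the Boolean products $Mv$, for $N$ vectors $v$ arriving online, are computed in $O(N^{3-\varepsilon})$ total time. The reduction below is of the kind given in~\cite{HKNS}.

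\begin{theorem}
Let $0<\gamma\le1$ and $\varepsilon>0$ be constants. Under the OMv conjecture, no data structure with polynomial preprocessing time can report a DFS forest after any set of at most $n^\gamma$ vertex failures in $O(n^{1+\gamma-\varepsilon})$ time.
\end{theorem}

\begin{proof}
We may assume $\varepsilon\le\gamma$. Let $k=\lfloor N^\gamma\rfloor$, and split the columns of $M$ into $\lceil N/k\rceil$ groups of $k$ columns, padding with zero columns. Each group defines a bipartite graph between the rows and its columns, with $n=N+k\le2N$ vertices. Preprocess all these graphs.

Given $v$, let the columns $j$ with $v_j=0$ fail in each graph, and ask for a DFS forest. Then $(Mv)_i=1$ exactly when row $i$ is not isolated in at least one of the forests. The time per vector is $O(N^{1-\gamma}\cdot N^{1+\gamma-\varepsilon})=O(N^{2-\varepsilon})$, which contradicts the conjecture.
\end{proof}

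\section{Conclusion}

A DFS tree of an undirected graph can be maintained under arbitrary vertex and edge updates in $O(n\log^2 n)$ deterministic worst case time. This determines the cost of explicit maintenance up to a factor of $O(\log^2 n)$.

We leave open whether $O(n)$ time, which is known for insertions alone~\cite{CDWZZ}, can be achieved in the fully dynamic setting. In our traversal one logarithm comes from the weight of the cover and the other from path halving, and we do not know how to avoid either. Also, the conditional lower bound for Theorem~\ref{thm:ft} relies on vertex failures. It does not rule out a faster algorithm for large sets of edge failures.

\begin{thebibliography}{99}\small

\bibitem{AA} A.~Aggarwal and R.~J. Anderson. A random NC algorithm for depth first search. \emph{Combinatorica} 8(1):1--12, 1988.

\bibitem{AAK} A.~Aggarwal, R.~J. Anderson and M.-Y. Kao. Parallel depth-first search in general directed graphs. \emph{SIAM J. Comput.} 19(2):397--409, 1990.

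\bibitem{ABR} S.~Alstrup, G.~S. Brodal and T.~Rauhe. Optimal static range reporting in one dimension. In \emph{STOC}, 2001.

\bibitem{BCCK} S.~Baswana, S.~R. Chaudhury, K.~Choudhary and S.~Khan. Dynamic DFS in undirected graphs: breaking the $O(m)$ barrier. In \emph{SODA}, pages 730--739, 2016. arXiv:1502.02481.

\bibitem{BGT} S.~Baswana, S.~K. Gupta and A.~Tulsyan. Fault tolerant and fully dynamic DFS in undirected graphs: simple yet efficient. In \emph{MFCS}, 2019. arXiv:1810.01726.

\bibitem{BS} J.~L. Bentley and J.~B. Saxe. Decomposable searching problems I: static-to-dynamic transformation. \emph{J. Algorithms} 1(4):301--358, 1980.

\bibitem{CDWZ} L.~Chen, R.~Duan, R.~Wang and H.~Zhang. Improved algorithms for maintaining DFS tree in undirected graphs. Early version of arXiv:1607.04913, 2016.

\bibitem{CDWZZ} L.~Chen, R.~Duan, R.~Wang, H.~Zhang and T.~Zhang. An improved algorithm for incremental DFS tree in undirected graphs. In \emph{SWAT}, 2018.

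\bibitem{HMP} T.~Hagerup, P.~B. Miltersen and R.~Pagh. Deterministic dictionaries. \emph{J. Algorithms} 41(1):69--85, 2001.

\bibitem{HKNS} M.~Henzinger, S.~Krinninger, D.~Nanongkai and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. In \emph{STOC}, 2015.

\bibitem{Khan} S.~Khan. Near optimal parallel algorithms for dynamic DFS in undirected graphs. In \emph{SPAA}, 2017. arXiv:1705.03637.

\bibitem{NS} K.~Nakamura and K.~Sadakane. A space-efficient algorithm for the dynamic DFS problem in undirected graphs. In \emph{WALCOM}, 2017.

\bibitem{ST} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.} 26(3):362--391, 1983.

\bibitem{Tarjan} R.~E. Tarjan. Depth-first search and linear graph algorithms. \emph{SIAM J. Comput.} 1(2):146--160, 1972.

\end{thebibliography}
\end{document}
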